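\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\W{\mathcal W}
\def\HH{\mathcal H}
\def\FF{\mathcal F}
\def\al{\alpha}
\def\be{\beta}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\De{\Delta}
\def\bxi{\boldsymbol\xi}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Self-similarity and arithmeticity]{Self-similarity and arithmeticity of hyperbolic Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
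\maketitle

Suppose that $\La$ has finite index in a group $\Ga$. Homomorphisms $\varphi:\La\to\Ga$ are known as {\em virtual endomorphisms} of $\Ga$, and $\varphi$ is {\em essential} if no nontrivial normal subgroup $N$ of $\Ga$ satisfies $N\subset\La$ and $\varphi(N)\subset N$. Kapovich \cite{K} proved that an irreducible lattice in a semisimple algebraic Lie group has an essential virtual endomorphism exactly when it is virtually isomorphic to an arithmetic lattice. He proposed extending this theorem to Gromov-hyperbolic groups, and in particular to hyperbolic Poincar\'e duality groups.

\begin{question}
Does an essential virtual endomorphism force arithmeticity when no ambient Lie group is given?
\end{question}

We show that it does for all such duality groups. A hyperbolic group $\Ga$ is a {\em $PD(n)$ group} if it is torsion-free and $H^i(\Ga;\Z\Ga)$ is $\Z$ for $i=n$ and zero otherwise. The {\em abstract commensurator} $\Comm(\Ga)$ is the group of isomorphisms between finite index subgroups of $\Ga$, two of them being identified if they agree on a finite index subgroup. An action of $\Ga$ on the rooted tree of words in a finite alphabet is {\em self-similar} if for each $g\in\Ga$ and each letter $x$ there is $g|_x\in\Ga$ with $g(xw)=g(x)\,g|_x(w)$ for all words $w$. No transitivity is assumed.

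\begin{thm}\label{main}
Let $\Ga$ be a hyperbolic group containing a $PD(n)$ group of finite index, $n\ge2$. The following conditions are equivalent:

a. A finite index subgroup of $\Ga$ is isomorphic to an arithmetic lattice in a semisimple Lie group.

b. $\Ga$ has an essential virtual endomorphism.

c. $\Ga$ has a faithful self-similar action.

d. The image of $\Ga$ in $\Comm(\Ga)$ has infinite index.
\end{thm}

Together with Mostow rigidity, this gives

\begin{cor}
Let $M$ be a closed negatively curved manifold of dimension at least $3$. Then $\pi_1(M)$ has a faithful self-similar action if and only if $M$ is homotopy equivalent to an arithmetic locally symmetric manifold. For all other $M$, the group $\pi_1(M)$ has finite index in its abstract commensurator.
\end{cor}

For the Gromov--Thurston manifolds, the last assertion was conjectured in \cite{K}.

\medskip
The difficult implication is d$\Rightarrow$a, in which a Lie group has to be constructed. It rests on two further theorems. Following \cite{LKM}, call a one-ended hyperbolic group {\em geometrically rigid} if no pair of points separates its boundary.

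\begin{thm}\label{envelope}
Let $\Ga$ be a hyperbolic group which is a $PD(n)$ group with $n\ge3$, or is geometrically rigid.

1. There is a constant $K$ such that every isomorphism $\varphi$ between finite index subgroups of $\Ga$ admits a $\varphi$-equivariant $(K,K)$-quasi-isometry $\Ga\to\Ga$.

2. If $\Ga$ has no nontrivial finite normal subgroup, then there are a locally compact group $H$ and a homomorphism $\Comm(\Ga)\to H$ with dense image which embeds $\Ga$ as a uniform lattice.
\end{thm}

Part 1 proves Conjecture 1.1 of Lazarovich, Krishna and Mj \cite{LKM}, whose paper is the closest earlier work. They showed, for residually finite $\Ga$, that the distortion of $\varphi$ is uniformly bounded {\em on average}. We remove residual finiteness from this estimate, and then pass from the average bound to a pointwise one. The latter step is the main part of the proof.

\begin{thm}\label{td}
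If a hyperbolic $PD(n)$ group, $n\ge2$, is a uniform lattice in a totally disconnected locally compact group $G$, then $G$ has a compact open normal subgroup.
\end{thm}

Cases of Theorem \ref{td} have been deduced from cases of the Hilbert--Smith conjecture: under a pinching assumption in \cite{BFS}, using \cite{Mj}, and for boundary spheres of dimension at most $3$ in \cite{MSSW}. For all boundary spheres it would also follow from the proof of that conjecture announced in \cite{OAI}. Our argument is direct and does not require the boundary to be a manifold. For arithmeticity criteria in which the commensurations are assumed to preserve a given geometric structure, see \cite{FW,Hao}.

The only unpublished result we use is \cite[Theorem B]{LKM}. It is needed for the geometrically rigid case of Theorem \ref{envelope}, but not for Theorem \ref{main}.

\medskip
We first dispose of the easy implications in Theorem \ref{main}. A lattice which is a hyperbolic group is irreducible, and an essential virtual endomorphism of a finite index subgroup is also one of $\Ga$. So a$\Rightarrow$b follows from Kapovich's theorem. The implication b$\Rightarrow$c is the standard construction of a self-similar action from a virtual endomorphism \cite{Nek}. The next proof follows the treatment of non-arithmetic lattices in \cite{K}.

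\begin{lem}
In Theorem \ref{main}, c implies d.
\end{lem}
\proof Suppose that d fails, and consider a faithful self-similar action. A finite index $PD(n)$ subgroup $\Ga_0$ embeds in $C=\Comm(\Ga)$ with finite index. Choose a finite index subgroup $\La\subset\Ga_0$ which is normal in $C$, fixes all letters $x$, and is mapped into $\Ga_0$ by all the homomorphisms $\varphi_x(g)=g|_x$.

Subgroups of infinite index in $\Ga_0$ have cohomological dimension less than $n$ \cite{St}. Hence, if $\varphi_x|\La$ is injective, its image has finite index, and it is conjugation by an element of $C$. Let $N$ be the intersection of $\La$ with all $C$-conjugates of the kernels of the remaining maps $\varphi_x|\La$. This is a finite intersection of nontrivial normal subgroups of $\La$. It is nontrivial, since two such subgroups with trivial intersection would commute and produce a copy of $\Z^2$. Now $\varphi_x(N)\subset N$ for all $x$, so by induction $N$ fixes every word. This contradicts faithfulness. \qed

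\medskip
We turn to Theorem \ref{envelope}. Isomorphisms between finite index subgroups descend to the quotient of $\Ga$ by its maximal finite normal subgroup, and equivariant quasi-isometries lift back with controlled constants. So we assume that this subgroup is trivial. Then $\Ga$ is a commensurated subgroup of the countable group $C=\Comm(\Ga)$.

Fix a finite symmetric generating set $S$, with word metric $d$, word length $|\cdot|$, balls $B_R$ about $1$ and Gromov products $(x|y)_z$. We omit $z$ when $z=1$. Let $\bar\Ga=\Ga\cup\partial\Ga$; this space carries no $\Ga$-invariant probability measure. The letter $K$ denotes constants which may change from line to line but never depend on an element of $C$.

Take the Cayley graph with edge set $\Ga\times S$, and give its edges independent random lengths, uniformly distributed in $[1,2]$. Almost surely, any two vertices $x,y$ are joined by a unique shortest path $q(x,y)$, which we also regard as an integral $1$-chain. The next lemma is a random version of Mineyev's bicombing \cite{Min2}. Coalescence of these paths was studied by Basu and Mj \cite{BaM}.

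\begin{lem}\label{area}
For all $x,y,z\in\Ga$,
$$\E\|q(x,y)+q(y,z)+q(z,x)\|_1\le K.$$
\end{lem}
\proof Let $I$ be the initial segment of length $\lfloor(y|z)_x\rfloor$ of a word geodesic from $x$ to $y$. The random paths are uniform quasigeodesics. So there is an integer $r\ge1$, independent of $x,y,z$, such that both $q(x,y)$ and $q(x,z)$ pass within $r$ of each vertex of $I$. Put $L=14r$. Call a subsegment $\sigma\subset I$ with $2L$ edges {\em good} if its edges are shorter than $1+\frac1{10L}$ and all other edges in its $3L$-neighborhood are longer than $\frac32$.

Consider a shortest path whose ends are within $r$ of the two ends of a good $\sigma$. Its random length is less than $2L+4r+\frac15$, so it stays in the $3L$-neighborhood of $\sigma$. It has at least $2L-2r$ edges, so at most $12r$ of them are outside $\sigma$. It therefore meets $\sigma$ on both sides of the midpoint. Between these two points it follows $\sigma$, since leaving $\sigma$ costs at least $\frac12$ and saves less than $\frac15$. Thus $q(x,y)$ and $q(x,z)$ both contain the midpoint of every good segment.

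The probability of being good has a positive lower bound, and these events are independent for segments with disjoint $3L$-neighborhoods. Let $x'$ be the last midpoint of a good segment, or $x$ if there is none. Then the expected distance from $x'$ to the end of $I$ is bounded. Define $y',z'$ in the same way. The chain in the lemma equals $q(x',y')+q(y',z')+q(z',x')$, and the ends of the three segments $I$ are within bounded distance of each other. \qed

\medskip
Let $\theta(x,y)(v)$ be the probability that $q(x,y)$ passes within $r$ of the vertex $v$. The function $\theta(x,y):\Ga\to[0,1]$ is finitely supported, depends equivariantly on $(x,y)$, and equals $1$ on word geodesics from $x$ to $y$. The choice of $r$ and Lemma \ref{area}, applied with two adjacent vertices, give
\begin{equation}\label{theta}
\begin{gathered}
d(x,y)\le\|\theta(x,y)\|_1\le K(d(x,y)+1),\\
\<\theta(x,y),\theta(x,z)\>\ge(y|z)_x,\\
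\|\theta(x,y)-\theta(x',y')\|_1\le K\big(d(x,x')+d(y,y')\big).
\end{gathered}
\end{equation}

\begin{lem}\label{fill}
There is a simply connected simplicial complex $X$ with a free cocompact $\Ga$-action such that the following holds for one of the coefficient rings $\R$, $\Z/2$. For each finitely supported $1$-cochain $\omega$ there is a finitely supported $0$-cochain $u$ with
$$\|\omega-\delta u\|_1\le K\|\delta\omega\|_1.$$
Over $\Z/2$, the norm is the size of the support.
\end{lem}
\proof Since $\Ga$ is one-ended, $H^1_c(X)=0$. So it suffices to find a finitely supported $\omega'$ with $\delta\omega'=\delta\omega$ and $\|\omega'\|_1\le K\|\delta\omega\|_1$. For geometrically rigid groups and $\Z/2$ coefficients, this is the statement of \cite[Theorem B]{LKM}.

For a $PD(n)$ group, take a contractible Rips complex $X$ and real coefficients. By duality there are chain maps $\phi:C_c^*(X)\to C_{n-*}(X)$ and $\psi:C_{n-*}(X)\to C^*_c(X)$, and a homotopy $h$, with $1-\psi\phi=\delta h+h\delta$. They are equivariant up to the orientation character, hence bounded for the $\ell^1$-norms. Hyperbolic groups satisfy a linear isoperimetric inequality for real cycles of every positive dimension \cite{Min1}. As $n-2\ge1$, the cycle $\phi\delta\omega$ bounds a finite chain $y$ with $\|y\|_1\le K\|\delta\omega\|_1$. Take $\omega'=\psi y+h\delta\omega$. \qed

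\medskip
We can now bound the average distortion. The plan of pulling back a bicombing and filling the resulting cochains is that of \cite{LKM}.

\begin{prop}\label{average}
Let $c\in C$, $\La=\Ga\cap c^{-1}\Ga c$ and $\varphi(g)=cgc^{-1}$ for $g\in\La$. There is a $\varphi$-equivariant map $\Phi:\Ga\to\Ga$ such that
$$\sum_{g\in\La\backslash\Ga}\ \sum_{s\in S}d(\Phi(g),\Phi(gs))\le K[\Ga:\La].$$
\end{prop}
\proof Start with any $\varphi$-equivariant map $\Psi:X^0\to\Ga$; it is a quasi-isometry. For an edge $e$ of the Cayley graph and an edge $(x,y)$ of $X$, let $\omega_e(x,y)$ be the coefficient of $e$ in $q(\Psi x,\Psi y)$, taken in the ring of Lemma \ref{fill}. The random cochain $\omega_e$ takes finitely many values, all finitely supported. For one $e$ in each $\varphi(\La)$-orbit, choose $u_e$ as a function of $\omega_e$ by Lemma \ref{fill}, and extend this rule equivariantly. Then $u(x)=\sum_eu_e(x)e$ is a finite $1$-chain, and $\mu(x)=\Psi x-\partial u(x)$ is a $0$-chain with coefficient sum $1$. Both take finitely many values.

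On such $0$-chains put $\dist(\mu,\mu')=\inf\{\|z\|_1:\partial z=\mu-\mu'\}$. This extends the metric $d$, and for an edge $(x,y)$ of $X$ we have
$$\dist(\mu(x),\mu(y))\le\sum_e|(\omega_e-\delta u_e)(x,y)|.$$
Count in two ways the $\La$-orbits of pairs consisting of a simplex of $X$ and an edge $e$. By Lemmas \ref{fill} and \ref{area},
$$\sum_{(x,y)\bmod\La}\E\dist(\mu(x),\mu(y))\le K\sum_{e\bmod\varphi(\La)}\E\|\delta\omega_e\|_1\le K[\Ga:\La].$$

It remains to replace chains by points. The functions $h_x(v)=\E\dist(\mu(x),v)$ on $\Ga$ depend $\varphi$-equivariantly on $x$ and satisfy $h_x(v)+h_x(v')\ge d(v,v')$. The set of all functions satisfying this inequality has an equivariant retraction onto the injective hull of $\Ga$ which is $1$-Lipschitz for the supremum distance. Since $\Ga$ is hyperbolic, each point of the hull is within bounded distance of a function $d(v,\cdot)$. See \cite[Propositions 1.3, 3.1, 3.7]{Lang} for these facts. Retract $h_x$ and choose such a point $v=\Phi(x)$, equivariantly in $x$. Then
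$$d(\Phi x,\Phi y)\le\|h_x-h_y\|_\infty+K\le\E\dist(\mu(x),\mu(y))+K.$$
Restrict $\Phi$ to an orbit $\Ga x_0$, and join $gx_0$ to $gsx_0$ by translates of fixed edge paths to obtain the estimate. \qed

\medskip
We assemble these maps into a single one. Choose one $c$ in each double coset $\De=\Ga c\Ga$ and put $p(\ga cg)=\ga\Phi(g)$. This defines $p:C\to\Ga$ with $p(\ga x)=\ga p(x)$ for $\ga\in\Ga$. For each $x\in C$, the map $g\mapsto p(xg)$ is a quasi-isometry of $\Ga$, whose boundary map we write as $\xi\mapsto x\xi$. Set
$$D=p^{-1}(1),\qquad[x]=p(x)^{-1}x\in D,\qquad\ell(x,y)=d(p(x),p(xy)).$$
We identify functions on $D$ with left $\Ga$-invariant functions on $C$, such as $\ell(\cdot,y)$. The number $\deg(a)=|D\cap\Ga a\Ga|$ is finite for each $a\in C$.

Call a random element $b$ of $D$ {\em balanced} if $[bg]$ has the same law as $b$ for all $g\in\Ga$. Equivalently, its law is a mixture of the uniform laws on the sets $D\cap\De$. For $A\subset D$, let $\dens(A)$ be the supremum of $\PP(b\in A)$ over balanced $b$; this is countably subadditive. A function $h:D\to[0,\infty)$ is {\em tight} if $\dens\{h>R\}\to0$ as $R\to\infty$. Proposition \ref{average} gives
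\begin{equation}\label{energy}
\E\,\ell(b,g)\le K|g|\qquad\text{for all balanced $b$ and all $g\in\Ga$.}
\end{equation}
If $b,c$ are independent and balanced, then $[bc]$ is balanced, because $bcg=b\,p(cg)\,[cg]$. Taking $c$ uniform on $D\cap\Ga a\Ga$, we deduce
\begin{equation}\label{shift}
\dens\{b:[ba]\in A\}\le\deg(a)\dens(A).
\end{equation}

The next three lemmas show that products, boundary maps and inverses are also controlled on average.

\begin{lem}\label{product}
If $b,c$ are independent and balanced, then $\E\,\ell(b,c)\le K$. Moreover, $\ell(\cdot,a)$ is tight for each $a\in C$.
\end{lem}
\proof We may take $b,c$ uniform on $D\cap\De$ and $D\cap\De'$. Let $\Omega$ be the quotient of $\De\times\De'$ by the relations $(x\ga,y)\sim(x,\ga y)$, $\ga\in\Ga$. It has commuting free left and right $\Ga$-actions, and the values of $(b,c)$ represent the left orbits. Divide the counting measure on $\Omega$ by the number of these orbits. The function
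$$u(x,y)=\theta\big(p(xy),p(xp(y))\big)(1)$$
on $\Omega$ is finitely supported. Summing over left orbits and using \eqref{theta} and \eqref{energy}, we get $\E\,\ell(b,c)\le\|u\|_1$ and, for $s\in S$,
$$\|u(\cdot\,s)-u\|_1\le K\,\E\big(\ell(bc,s)+\ell(b,p(cs))\big)\le K.$$
Nonamenability of $\Ga$, applied to each right orbit, gives $\|u\|_1\le K\sum_s\|u(\cdot\,s)-u\|_1$. This proves the first claim. For the second, $\ell(b,a)\le\ell(b,p(a))+\ell(bp(a),[a])$ has expectation at most $K|p(a)|+K\deg(a)$. \qed

\medskip
Let $(w_k)$ be the simple random walk on $\Ga$. It converges almost surely to a point $\xi\in\partial\Ga$ \cite{Kai}. We write $(w^i_k)$ and $\xi^i$, $i=1,2,3$, for independent copies. All walks are independent of the other random choices.

\begin{lem}\label{boundary}
Uniformly over balanced $b$:

1. $(p(bw_k)\,|\,b\xi)\to\infty$ in probability as $k\to\infty$.

2. $\E\,(b\xi^1|\,b\xi^2)\le K$.
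\end{lem}
\proof We may take $b$ uniform on $D\cap\De$. Give $\De$ the counting measure divided by $|D\cap\De|$. The right $\Ga$-action is free, so by Kesten's theorem the operator $Pu(x)=\E\,u(xw_1)$ on $\ell^2(\De)$ has norm $\varrho<1$, independent of $\De$.

1. The function $u(x)=\sum_s\theta(p(x),p(xs))(1)$ is bounded by $|S|$ and has $\|u\|_1\le K$, so $\|u\|_2\le K$. If $(p(bw_j)|p(bw_{j+1}))\le R$, then $u(\ga bw_j)\ge1$ for some $\ga\in B_{R+K}$. This has probability at most
$$\<1_{B_{R+K}(D\cap\De)},P^ju\>\le K|B_{R+K}|^{1/2}\varrho^j.$$
For $R=\eta j$ with a small fixed $\eta>0$, the bound is summable in $j$. So, with probability tending uniformly to $1$, we have $(p(bw_j)|p(bw_{j+1}))>\eta j$ for all $j\ge k$. The claim follows from the chain inequality $e^{-\kappa(x_0|x_l)}\le K\sum_{j<l}e^{-\kappa(x_j|x_{j+1})}$, which holds in $\Ga$ for a small $\kappa>0$.

2. Put $J_k(x)=\E\,\theta(p(x),p(xw_k))(1)$. For an independent uniform $s\in S$,
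$$(J_{k+1}-PJ_k)(x)=\E\big(\theta(p(x),p(xsw_k))-\theta(p(xs),p(xsw_k))\big)(1).$$
This function is bounded by $1$, and its $\ell^1$-norm is at most $K$ by \eqref{theta} and \eqref{energy}. Hence $\|J_{k+1}\|_2\le\varrho\|J_k\|_2+K$. Since $\|J_0\|_2\le K$, we get $\|J_k\|_2\le K$ for all $k$. On the other hand,
$$\|J_k\|_2^2=\E\<\theta(1,p(bw_k^1)),\theta(1,p(bw_k^2))\>\ge\E\,(p(bw_k^1)|p(bw_k^2)).$$
Apply Fatou's lemma. \qed

\medskip
Fix a metric on $\bar\Ga$, and let $O_R\subset\bar\Ga^3$ be the open set of triples with pairwise distances greater than $1/R$. If $t\in gO_R$, then $g$ is close to all three sides of the triangle $t$. Therefore
\begin{equation}\label{center}
\operatorname{diam}\{g\in\Ga:t\in gO_R\}\ \text{ is bounded in terms of $R$ alone.}
\end{equation}
For $b\in D$ put $b^*=[b^{-1}]$, so that $b^{-1}=p(b^{-1})b^*$. The use of boundary measures in the next proof is modeled on Adams \cite{Ad}.

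\begin{lem}\label{inverse}
1. For each $\eps>0$ there is $L$ such that $\dens\{b:b^*\in A\}\le\eps+L\dens(A)$ for all $A\subset D$. In particular, if $h$ is tight, so is $b\mapsto h(b^*)$.

2. The function $b\mapsto|p(b^{-1})|$ is tight.
\end{lem}
\proof 1. The fibers of $b\mapsto b^*$ are the finite sets $b\Ga\cap D$. We claim that $\nu(b)=|b\Ga\cap D|$ is tight. If not, there are $\eps>0$ and elements $b_j$, uniform on sets $D\cap\De_j$, with $\PP(\nu(b_j)\ge j)\ge\eps$.

Fix $M$ with $\sum_{g\in\Ga}e^{-M|g|}<\infty$. For $b\in D$, let $\pi_b$ be the probability measure on $\Ga$ proportional to $g\mapsto e^{-M|p(bg)|}$. After passing to a subsequence, $\pi_{b_j}$ converges in law to a random probability measure $\pi$ on $\bar\Ga$. For $s\in S$, the measures $s\pi_{[bs]}$ and $\pi_b$ agree up to a factor of at most $e^{2M\ell(b,s)}$, which is tight. Taking a joint limit, we obtain $\pi'$ with the law of $\pi$ such that $s\pi'$ is equivalent to $\pi$. Thus the support of $\pi$ has a $\Ga$-invariant law. It is almost surely infinite: otherwise, averaging the uniform measures on the finite supports would give an invariant probability measure on $\bar\Ga$.

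Hence there are $R$ and $\eta>0$ such that $\pi^{\otimes3}(O_R)>\eta$ with probability greater than $1-\eps/2$. This is an open condition, so the same holds for $\pi_{b_j}$ when $j$ is large. If $b,bg\in D$, then $g\pi_{bg}=\pi_b$. So by \eqref{center}, the sum of $\pi_b^{\otimes3}(O_R)$ over any one fiber is at most a constant $K_R$. It follows that
$$\frac{\eps\eta}2\le\E\big(\pi_{b_j}^{\otimes3}(O_R)\,1_{\nu(b_j)\ge j}\big)\le\frac{K_R}j,$$
which is false for large $j$. This proves the claim.

The map $b\mapsto b^*$ sends $D\cap\De$ to $D\cap\De^{-1}$, and it is at most $L$-to-one on $\{\nu\le L\}$. By the claim, $\deg(a)/\deg(a^{-1})$ is bounded above on $C$. This ratio equals $[\Ga:\La]/[\Ga:a\La a^{-1}]$ for any sufficiently deep finite index subgroup $\La$. It is therefore a homomorphism, and so is identically $1$. Thus $\dens\{b:b^*\in A\}\le\dens\{\nu>L\}+L\dens(A)$.

2. Write $e(b)=p(b^{-1})$. For $s\in S$ we have $[bs]^{-1}=s^{-1}b^{-1}p(bs)$, and hence
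$$d\big(e(b),s\,e([bs])\big)=\ell(b^*,p(bs)).$$
This is tight, since $|p(bs)|$ is tight and so is $\ell(b^*,g)$ for each fixed $g$. Let $\lambda$ be any weak limit on $\bar\Ga$ of the laws of $e(b_j)$, with $b_j$ balanced. We obtain a coupling of $\lambda$ and $s\lambda$ in which the two points are either equal or both in $\Ga$. So the restriction of $\lambda$ to $\partial\Ga$ is invariant, and must be zero. This means that $|e|$ is tight. \qed

\medskip
We are ready to construct $H$. It will be the closure of $C$ in an orthogonal representation by the translations $T_a\phi(x)=\phi(xa)$.

Let $c_1,c_2,\dots$ be independent balanced elements with a common law which charges every point of $D$. Let $m$ be a weak$^*$ cluster point, in the dual of $\ell^\infty(D)$, of the Ces\`aro averages of the laws of $[c_1\cdots c_j]$. This mean is a limit of balanced laws, so estimates for bounded functions which are uniform over balanced laws hold for $m$. We have $m(T_g\phi)=m(\phi)$ for $g\in\Ga$, and $\E\,m(T_{c_1}\phi)=m(\phi)$. Consequently,
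\begin{equation}\label{bounded}
m(T_a\phi)\le K_a\,m(\phi)\qquad(\phi\ge0,\ a\in C),
\end{equation}
where $K_a=1/\PP(c_1=[a])$ depends only on $\Ga a\Ga$. Define balanced elements $x_j$ by $x_1=c_1$ and $x_{j+1}=[c_{j+1}x_j]$. We will use the following martingale argument, familiar from Furstenberg's work on stationary measures \cite{Fu}.

\begin{lem}\label{martingale}
For all $\phi\in\ell^\infty(D)$ and $\al\in C$, almost surely
$$m(T_{\al x_j}\phi)-m(T_{x_j}\phi)\to0.$$
\end{lem}
\proof The bounded function $u(x)=m(T_x\phi)$ is left $\Ga$-invariant and satisfies $\E\,u(c_1x)=u(x)$. So $u(x_j)$ is a bounded martingale, and $\sum_j\E\big(u(c_{j+1}x_j)-u(x_j)\big)^2<\infty$. The event $c_{j+1}=[\al]$ is independent of $x_j$ and has a fixed positive probability. Hence $\sum_j\E\big(u(\al x_j)-u(x_j)\big)^2<\infty$. \qed

\medskip
Let $\W$ be the space of bounded left $\Ga$-equivariant maps $V:C\to\ell^2(\Ga)$, with the Hilbert seminorm $\|V\|_m^2=m(\|V(\cdot)\|_2^2)$. Each $T_a$ is a bounded operator on $\W$, by \eqref{bounded}.

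The group $\Ga$ acts cocompactly on the space $\Theta$ of triples of distinct points of $\partial\Ga$. So there is a continuous $f_0\ge0$ on $\bar\Ga^3$, supported in some $O_R$, with $\sum_\ga f_0(\ga^{-1}t)\ge1$ on $\Theta$. Put $f(t)(\ga)=f_0(\ga^{-1}t)$. By \eqref{center}, $f:\bar\Ga^3\to\ell^2(\Ga)$ is a bounded equivariant map, continuous at each point of $\Theta$. With $\bxi=(\xi^1,\xi^2,\xi^3)$, define $F\in\W$ by
$$F(x)=\E\,f(x\bxi).$$
By Lemma \ref{boundary}, the triple $b\bxi$ lies in a fixed compact subset of $\Theta$ with probability as close to $1$ as we wish, uniformly over balanced $b$.

\begin{lem}\label{approx}
For $a\in C$ and $\eps>0$ there are a finite set $\FF\subset\W$ and a set $A\subset D$ with $\dens(D\setminus A)<\eps$ such that, for each $c\in A$, some $V,V'\in\FF$ satisfy
$$\|T_cT_aF-V\|_m<\eps,\qquad\|T_aF-T_cV'\|_m<\eps.$$
\end{lem}
\proof For $y\in C$ put $|y|_m=\sup_Rm(\min\{R,\ell(\cdot,y)\})$. The function $c\mapsto|c|_m$ on $D$ is tight by Lemma \ref{product}. Since $|c^{-1}|_m\le K|p(c^{-1})|+|c^*|_m$, so is $c\mapsto|c^{-1}|_m$, by Lemma \ref{inverse}. By \eqref{shift} and Lemma \ref{inverse} again, the functions
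\begin{equation}\label{twotight}
c\mapsto\big|[cag]\big|_m,\qquad c\mapsto\big|[c^*ag]^{-1}\big|_m
\end{equation}
are tight {\em uniformly in $g\in\Ga$}, because $\deg(ag)=\deg(a)$.

Let $R$ and $k$ be integers, to be chosen in this order. Define a bounded left $\Ga$-invariant function on $C$ by
$$\be(x)=\E\max\big\{\|f(t)-f(x\bxi)\|_2:\ t\in\Ga^3,\ d(t^i,p(xw_k^i))\le R\text{ for all }i\big\}.$$
For fixed $R$, Lemma \ref{boundary} and the continuity of $f$ show that $\E\,\be(b)\to0$ as $k\to\infty$, uniformly over balanced $b$.

For $y\in C$ define $V_y\in\W$ by $V_y(x)=\E\,f(t)$, where $t^i=p\big(x\,p(yw_k^i)\big)$. Then
$$\|F(xy)-V_y(x)\|_2\le\be(xy)+K\,\PP\big(\tau(x,y,w_k)>R\big),$$
where
$$\tau(x,y,g)=d\big(p(xyg),p(x\,p(yg))\big)=\ell\big(x\,p(yg),[yg]\big)=\ell\big(xyg,[yg]^{-1}\big).$$
Take $V=V_{ca}$ and $V'=V_{c^{-1}a}$. Use the inequality for $(x,y)=(z,ca)$ and for $(x,y)=(zc,c^{-1}a)$, and apply $m$ in the variable $z$. The last two expressions for $\tau$, with the $\Ga$-invariance of $m$ and \eqref{bounded} respectively, give
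\begin{align*}
m(\|T_cT_aF-V\|_2)&\le m(T_{ca}\be)+K\,\E\min\big\{1,\big|[caw_k]\big|_m/R\big\},\\
m(\|T_aF-T_cV'\|_2)&\le m(T_a\be)+KK_a\,\E\min\big\{1,\big|[c^*aw_k]^{-1}\big|_m/R\big\}.
\end{align*}
Average over $c\in D\cap\De$. By \eqref{twotight}, a large $R$ makes the last terms small for all $k$ and all $\De$. A large $k$ then makes the terms containing $\be$ small for all $\De$, by \eqref{shift} and because products of independent balanced elements are balanced. All our maps are bounded by $\sup\|f\|_2$. So Markov's inequality gives the two required estimates for $c$ outside a set with $\dens<\eps/2$.

Finally, $V_y$ depends only on the list $(p(yg))_{|g|\le k}$. The functions $|p(cag)|=\ell(c,ag)$ and $|p(c^{-1}ag)|\le|p(c^{-1})|+\ell(c^*,ag)$ of $c$ are tight, by Lemmas \ref{product} and \ref{inverse}. After discarding another set with $\dens<\eps/2$, only finitely many $V,V'$ occur. \qed

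\begin{prop}\label{isometry}
$C$ acts isometrically on the linear span of $\{T_aF:a\in C\}$.
\end{prop}
\proof Let $U$ be in the span, $\al\in C$ and $\eps>0$. By Lemma \ref{approx}, there is a finite set $\FF\subset\W$ such that for every $j$, with probability at least $\frac12$, we have $\|U-T_{x_j}V\|_m<\eps$ for some $V\in\FF$. Apply Lemma \ref{martingale} to the functions $\|V(\cdot)\|_2^2$, $V\in\FF$. For large $j$ we find a value $c$ of $x_j$ and $V\in\FF$ with
$$\|U-T_cV\|_m<\eps,\qquad\big|\,\|T_\al T_cV\|_m-\|T_cV\|_m\big|<\eps.$$
By \eqref{bounded}, $\big|\,\|T_\al U\|_m-\|U\|_m\big|\le(2+K_\al^{1/2})\eps$. Let $\eps\to0$. \qed

\medskip
Let $\HH$ be the Hausdorff completion of this span. It is a separable Hilbert space with an orthogonal representation $\rho$ of $C$. Let $H$ be the closure of $\rho(C)$ in the orthogonal group of $\HH$, with the strong topology. It is a Polish group.

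\begin{prop}\label{lattice}
$H$ is locally compact, and $\rho$ embeds $\Ga$ as a lattice in $H$.
\end{prop}
\proof 1. We first show that $\Ga$ is discrete. Let $F^R(x)$ be the restriction of $F(x)$ to the $R$-ball about $p(x)$. By Lemma \ref{boundary} and \eqref{center}, $\|F-F^R\|_m\to0$, and $m(\|F^R\|_1)\ge\frac12$ for large $R$. In particular $\|F\|_m>0$. For $g\in\Ga$,
$$0\le\<T_gF^R,F^R\>_m\le K\,m\{b:|p(bg)|\le2R\}.$$
Recall the tight function $\nu$ from the proof of Lemma \ref{inverse}. For each $b$, at most $L|B_{2R}|$ elements $g$ satisfy both $|p(bg)|\le2R$ and $\nu([bg])\le L$. So the $m$-measures of these events are summable over $g$. Also, $m\{b:\nu([bg])>L\}\le\dens\{\nu>L\}$ for all $g$. Letting $g$, then $L$, then $R$ tend to infinity, we get $\<T_gF,F\>_m\to0$. Hence $\rho|\Ga$ has discrete image and finite, thus trivial, kernel. We identify $\Ga$ with $\rho(\Ga)$.

2. Next, for each $\eps>0$ there is a compact $Q\subset H$ with $\dens\{c:\rho(c)\notin Q\}<\eps$. Indeed, apply Lemma \ref{approx} infinitely many times to each $a$, with errors of small total sum. This gives a set $A\subset D$, with $\dens(D\setminus A)$ as small as we wish, such that $\{T_cT_aF:c\in A\}$ is totally bounded for every $a$. Since $c^{-1}=p(c^{-1})c^*$, Lemma \ref{inverse} allows us to require the same of $\{T_c^{-1}T_aF:c\in A\}$. Every sequence in $\rho(A)$ then has a subsequence converging strongly together with its inverses. So $\rho(A)$ is relatively compact in $H$.

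3. By step 2, the mean $m$ induces a Borel probability measure $\bar m$ on $\Ga\backslash H$. Choose countably many bounded continuous functions which separate probability measures on $\Ga\backslash H$. Almost surely, Lemma \ref{martingale} holds for all of them and for all $\al\in C$. By step 2, with positive probability $\rho(x_j)$ has a subsequence converging to some $h\in H$. In the limit, $\bar m\rho(\al)h=\bar mh$. So $\bar m$ is invariant under $\rho(C)$, and by density under $H$.

Lift $\bar m$ to a right invariant measure on $H$. It is positive on nonempty open sets, and finite on a neighborhood $U$ of $1$ because $\Ga$ is discrete. We conclude by Weil's argument. Let $U_0$ be a symmetric neighborhood with $U_0^2\subset U$. For any neighborhood $U_1\subset U_0$, only finitely many translates $U_1h$, $h\in U_0$, can be disjoint. So $U_0$ is totally bounded on the right and, being symmetric, on the left. As $H$ is Polish, $U_0$ is relatively compact. \qed

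\medskip
We now finish the proof of Theorem \ref{envelope}. By Bader, Furman and Sauer \cite[\S1.2]{BFS}, a non-uniform lattice embedding of a non-elementary hyperbolic group in a second countable locally compact group is virtually isomorphic either to an irreducible lattice in a semisimple Lie group, or to an $S$-arithmetic lattice with both real and non-archimedean factors, up to tree extension. Lattices of the second kind are not hyperbolic (see \cite[\S6]{BFS}). Non-uniform lattices of the first kind are virtually free or contain $\Z^2$. Since $\Ga$ is hyperbolic and one-ended, it is uniform in $H$. This proves part 2.

Write $H=\Ga Q$ with $Q$ compact, and choose a left equivariant $p':C\to\Ga$ with $\rho(x)\in p'(x)Q$. The maps $g\mapsto p'(cg)$, $c\in C$, have the required equivariance. They are uniformly Lipschitz, because $p'(x)^{-1}p'(xs)$ lies in the finite set $\Ga\cap QSQ^{-1}$. Moreover, $g^{-1}p'(c^{-1}p'(cg))$ lies in the finite set $\Ga\cap Q^{-1}Q^{-1}$. So the maps for $c$ and $c^{-1}$ are uniform coarse inverses, which proves part 1. \qed

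\medskip
We next prove Theorem \ref{td}. Let $\Ga$ be the lattice and $Y=\partial\Ga$. The group $G$ acts properly and cocompactly on a connected locally finite graph, and hence on $Y$, with compact kernel. Dividing by this kernel, we assume that the action on $Y$ is faithful, and we must show that $G$ is discrete. The idea is that cocompactness bounds the denominators of an invariant fundamental cycle, while a small compact subgroup would force them to be unbounded.

Let $X$ be the barycentric subdivision of a contractible Rips complex of the graph. Its simplices have $G$-invariant orientations and are fixed pointwise by their stabilizers. We use integral \v Cech cohomology. By \cite{BM} and \cite[Lemma 1.4]{Be}, $\dim Y=n-1$ and $X\cup Y$ is contractible. So the connecting map
$$H^{n-1}(Y)\to H^n_c(X)\cong\Z$$
is an isomorphism. Passing to an open subgroup of index at most $2$, we assume that $G$ acts trivially on these groups.

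\begin{lem}\label{cycle}
There is a $G$-invariant, locally finite, integral $n$-cycle $z$ in $X$ whose pairing $N$ with a generator of $H^n_c(X)$ is nonzero.
\end{lem}
\proof A fundamental cycle of $X/\Ga$ lifts to a $\Ga$-invariant cycle $z_0$ pairing to $1$ with a generator. The average of $gz_0$ over $g\in G/\Ga$ is a $G$-invariant real cycle with the same pairing. There are finitely many $G$-orbits of simplices. So such cycles are the solutions of a rational linear system in finitely many unknowns. Take a rational solution and clear denominators. \qed

\begin{lem}\label{top}
1. If $Z\subsetneq Y$ is closed, then $H^{n-1}(Z)=0$.

2. Let a finite group $B$ act on a closed set $Z\subset Y$, and let $Z'$ be the set of points with nontrivial stabilizer. If $H^{n-1}(Z'/B)=0$, then the transfer $H^{n-1}(Z)\to H^{n-1}(Z/B)$ is onto.
\end{lem}
\proof 1. Restriction from $Y$ to $Z$ is onto in the top degree $n-1$. The generator of $H^{n-1}(Y)$ is $\Ga$-invariant and vanishes on a neighborhood of a point. Some element of $\Ga$ moves $Z$ into this neighborhood, so the generator vanishes on $Z$.

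2. The quotient map $\pi:Z\to Z/B$ is open and finite-to-one, so $\dim Z/B\le n-1$. Hence $H^{n-1}(Z/B;\cdot)$ is right exact on sheaves. The transfer is induced by the map $\pi_*\Z\to\Z$ which sums a function over $B$. Its cokernel is a quotient of the constant sheaf on the closed set $Z'/B$, and therefore has vanishing $H^{n-1}$. \qed

\medskip
The space $Y$ is the inverse limit of its quotients by the compact open subgroups $U$ of $G$. By continuity of \v Cech cohomology, the generator of $H^{n-1}(Y)$ is pulled back from some $Y/U$. Suppose that $U\ne1$. Then $U$ contains a closed subgroup $A$ isomorphic to $\Z/l$ or to the $l$-adic integers $\Z_l$, for a prime $l$. The generator is the pullback of a class $u\in H^{n-1}(Y/A)$. Let $Y_j\subset Y$ and $X_j\subset X$ be the fixed sets of $l^jA$.

1. Suppose that $A=\Z/l$. Since $Y_0\ne Y$, Lemma \ref{top} shows that $u$ is the transfer of a class $v\in H^{n-1}(Y)$. Its pullback is then $\sum_{a\in A}a^*v=lv$, which is not a generator.

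2. Suppose that $A=\Z_l$. Every $Y_j$ is a proper subset of $Y$. For $j\ge1$, the points of $Y_j$ with nontrivial stabilizer in $A/l^jA$ form the set $Y_{j-1}$. By Lemma \ref{top} and induction, $H^{n-1}(Y_j/A)=0$ for all $j$.

The set $X_j\cup Y_j$ is closed in $X\cup Y$. By naturality of connecting maps, the image of $u$ in $H^n_c(X/A)$ restricts to zero in $H^n_c(X_j/A)$. So it is represented by a finitely supported cellular cocycle vanishing on $X_j/A$. Its pullback $\omega$ is an $A$-invariant finitely supported integral cocycle which vanishes on $X_j$ and generates $H^n_c(X)$. The $A$-orbit of a simplex outside $X_j$ has size divisible by $l^{j+1}$. Therefore $l^{j+1}$ divides $\<\omega,z\>=\pm N$, for every $j$. This contradicts Lemma \ref{cycle}.

Thus $U=1$, and Theorem \ref{td} follows. \qed

\medskip
It remains to prove d$\Rightarrow$a in Theorem \ref{main}. We may assume that $\Ga$ itself is a $PD(n)$ group.

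Suppose that $n\ge3$, and take $H$ from Theorem \ref{envelope}. It is a nonamenable hyperbolic locally compact group. By \cite[\S5]{CCMT}, it has a maximal compact normal subgroup, and the quotient $G$ is either totally disconnected or a rank one simple adjoint Lie group with finitely many components. The group $\Ga$ embeds in $G$ as a uniform lattice. The map $\Comm(\Ga)\to G$ is injective: an element $c$ of its kernel satisfies $cgc^{-1}=g$ for all $g\in\Ga\cap c^{-1}\Ga c$.

If $G$ were totally disconnected, it would be discrete by Theorem \ref{td}. Then $\Ga$ would have finite index in $G$, contrary to d. So $G$ is a rank one Lie group in which the commensurator of $\Ga$ is dense. By Margulis' criterion \cite[Chapter IX]{Mar}, a lattice with dense commensurator in such a group is arithmetic.

If $n=2$, then $\Ga$ is a closed hyperbolic surface group \cite{Eck}, and so has a finite index subgroup isomorphic to an arithmetic Fuchsian group. This completes the proof of Theorem \ref{main}. \qed

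\medskip
We close with two comments on the hypotheses.

1. Theorem \ref{envelope} fails for $n=2$, as the powers of a Dehn twist show.

2. For a geometrically rigid group with no nontrivial finite normal subgroup, the last argument leaves three possibilities: $\Ga$ has finite index in $\Comm(\Ga)$, or $\Ga$ is arithmetic, or $\Comm(\Ga)$ is dense in a non-discrete totally disconnected group containing $\Ga$ as a uniform lattice. We used Poincar\'e duality to exclude the third possibility, and to know that injective virtual endomorphisms have images of finite index.

\begin{question}
Does every residually finite group of the third kind have a faithful self-similar action?
\end{question}

\end{document}
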